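# Splitting every cut of a graph in half

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the edges of every $k$-edge-connected graph can be coloured red and blue so that each colour receives a fraction $\frac12\pm O(\log^2k/\sqrt k)$ of every cut. The error is independent of the number of vertices and is optimal up to the logarithmic factor. This proves the Proportional Splitting Hypothesis of Klein, Olver and Yeoh, and a 2007 conjecture of DeVos. It also proves the splitting hypothesis of Bang-Jensen and Yeo asymptotically.

## 1. Introduction

Graphs are finite and may have parallel edges. We write $\delta(S)$ for the set of edges leaving $S$, $d(S)=|\delta(S)|$, and $e(A,B)$ for the number of edges between $A$ and $B$.

Albin, Clemens, Hoare, Poggi-Corradini, Sit and Tymochko [1] ask how fairly the edges of a graph can be shared among spanning trees. They measure fairness one edge at a time. A much stronger requirement is fairness on every cut, and the basic question is whether even two parties can share a graph in this way.

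The **Proportional Splitting Hypothesis** [9, Conjecture 1.3] states that for each $\epsilon>0$, every sufficiently edge-connected graph has an edge set containing a fraction $\frac12\pm\epsilon$ of every cut. In 2007 DeVos conjectured that fractions between $\frac13$ and $\frac23$ can be achieved. This was open even with $\frac13$ replaced by an arbitrary positive constant [9, Conjecture 1.4].

The best previous results were as follows.

- A random colouring of an $n$-vertex graph has error $O(\sqrt{\log n/k})$ (Karger [8]).
- The hypothesis holds when all effective resistances are small, by the theorem of Marcus, Spielman and Srivastava [13]; see [7]. High edge-connectivity does not imply this condition.
- Following Anari and Oveis Gharan [2], OpenAI [14] proved the strong thin tree conjecture. This bounds a tree's share of every cut from above.
- Let $f(s,t)$ be the least $k$ such that every $k$-edge-connected graph splits into an $s$-edge-connected and a $t$-edge-connected spanning subgraph. Tree packing gives $f(s,t)\le2(s+t)$. Bang-Jensen and Yeo [3] conjectured that $f(k,k)\le 2k+O(1)$. The best bound was $f(k,k)\le3k+o(k)$, derived in [9] from [14].

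Put $\varepsilon_k=\log^2k/\sqrt k$. Below, $C$ denotes an absolute constant.

**Theorem 1.** Let $G$ be $k$-edge-connected, $k\ge2$, and let $F\subseteq E(G)$. There is $x:F\to\{\pm1\}$ such that
$$|x(F\cap\delta(S))|\le C\varepsilon_k\,d(S)\qquad\text{for all }S\subseteq V(G).$$

Taking $F=E(G)$ proves both proportional splitting conjectures. The factor $\varepsilon_k$ cannot be replaced by $o(1/\sqrt k)$; see Section 6.

**Corollary 2.**

(a) Let $p\in\mathbb R_{\ge0}^E$ give every nontrivial cut weight at least $k\ge2$. Each $p_e$ can be rounded up or down to an integer so that every cut changes by a factor $1\pm C\varepsilon_k$.

(b) $f(s,t)\le s+t+C\sqrt{s+t}\,\log^2(s+t)$.

(c) Let $\eta$ be the vector of edge probabilities of a random spanning tree, and let $0<\epsilon\le\frac12$. There is a random spanning tree $\tau$ with $\mathbb P(e\in\tau)\le(1+\epsilon)\eta_e$ for all $e$, every outcome of which satisfies
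$$|\tau\cap\delta(S)|\le C\epsilon^{-2}\log^4(1/\epsilon)\,\eta(\delta(S))\qquad\text{for all }S.$$

When $\eta$ is the fairest edge usage of [1], the law in (c) is within a factor $(1+\epsilon)^2$ of the minimum expected overlap. We do not obtain the additive $O(1)$ conjectured by Bang-Jensen and Yeo. Our proof uses the main theorem of the preprint [14] as a black box.

A set $S$ *splits* $U$ if $U\cap S$ and $U\setminus S$ are both nonempty. On a linearly ordered set, $\operatorname{alt}(S)$ is the number of consecutive pairs split by $S$. We deduce Theorem 1 from a statement with no connectivity assumption.

**Theorem 3.** Let $F$ be a graph of maximum degree at most $D$, where $D\ge2$, on a linearly ordered vertex set. There is $x:E(F)\to\{\pm1\}$ such that
$$|x(\delta_F(S))|\le C\varepsilon_D\big(d_F(S)+D\operatorname{alt}(S)\big)\qquad\text{for all }S.$$

**Outline.** Consider the chords joining the ends of all dyadic intervals. Under random signs some prefix cut is badly unbalanced, while alternating the signs by level balances all prefixes. So some signs must be chosen in response to others.

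We find those edges through a hierarchy of well-connected sets. Apart from a controlled number of exceptional nodes, a cut can descend the hierarchy only by canonical steps, so a single number at each node records its accumulated imbalance. A few *control edges* keep these numbers bounded. The large pieces of the hierarchy are coarsened and decomposed again, and each round halves the normalised size of every cut. One application of the Kadison–Singer theorem then signs all the other edges.

## 2. Tools

We use four known results.

**(A) Strong thin trees** [14]. Every $k$-edge-connected graph has a spanning tree with at most $Cd(S)/k$ edges in each cut $\delta(S)$.

**(B) Kadison–Singer in arbitrary rank** (Brändén [4, §6], and independently Cohen, extending [13]). Let $X_i$ be independent, finitely supported, random positive semidefinite matrices with $\sum\mathbb EX_i\preceq\mu I$ and $\mathbb E\operatorname{tr}X_i\le\eta$. Some outcome has $\sum X_i\preceq(\sqrt\mu+\sqrt\eta)^2I$. This follows from the usual form, with $\sum\mathbb EX_i=I$, by scaling and adding deterministic matrices of small trace.

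**(C) Lean decompositions** [5]. For each $K$, every graph has a tree decomposition with two properties. Adjacent bags share fewer than $K$ vertices. For $l<K$, no set of $l$ vertices meets all paths between two subsets of one bag that both have size greater than $l$.

**(D) Splitting off** [11]. In an Eulerian graph, the edges at any vertex can be completely split off while preserving the edge-connectivity between all other pairs of vertices.

**Lemma 4.** Let $H$ have nonnegative rational edge weights, and suppose every cut splitting $X\subseteq V(H)$ has weight at least $k$. Then $X$ has a linear order with $\operatorname{alt}(S)\le Cd_H(S)/k$ for all $S\subseteq V(H)$.

*Proof.* Scale the weights to even integers and split off the vertices outside $X$. No cut increases. Take a depth-first order of the tree given by (A). ∎

Let $E$ be a finite set. Suppose we are given finitely many *atoms* $a\in\mathbb R^E$ with weights $w_a>0$. Define
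$$\operatorname{price}(y)=\min\Big\{\sum_a w_az_a^2:\ y=\sum_a z_aa\Big\}.$$
The square root of the price is a norm on the span of the atoms.

**Lemma 5.** Suppose $\sum_a a(e)^2/w_a\le\rho$ for all $e$, and let $0<\varepsilon\le1$. Given disjoint pairs in $E$, there is $x\in\{\pm1\}^E$, with opposite signs on each pair, such that for every $y$ in the span of the atoms,
$$\Big|\sum_e x_ey_e^2\Big|\le8\varepsilon\|y\|_2^2+8\rho\operatorname{price}(y)/\varepsilon .$$

*Proof.* Put $v_e=(a(e)/\sqrt{\rho w_a})_a$, $Q=\sum v_ev_e^{T}+\varepsilon^{-2}I$ and $u_e=Q^{-1/2}v_e$. Then $|u_e|\le\varepsilon$ and $U=\sum u_eu_e^T\preceq I$.

For each pair $\{e,f\}$, choose uniformly between $2(u_eu_e^T\oplus u_fu_f^T)$ and $2(u_fu_f^T\oplus u_eu_e^T)$. Treat an unpaired $e$ in the same way, with $u_f=0$. Add deterministic matrices of trace at most $4\varepsilon^2$ summing to $(I-U)\oplus(I-U)$, and apply (B).

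Give sign $+1$ to the elements placed in the first block and $-1$ to the others. The two blocks give
$$\pm\sum x_eu_eu_e^T\preceq\big((1+2\varepsilon)^2-1\big)I\preceq8\varepsilon I.$$
Write $y_e=\langle v_e,\zeta\rangle$ with $|\zeta|^2=\rho\operatorname{price}(y)$, and evaluate at $Q^{1/2}\zeta$. ∎

## 3. A coarsening lemma

The next lemma coarsens a graph in which large sets have large boundary, so that cuts become much smaller. Its first step is a sublinear expander decomposition in the spirit of [10]. In this section $C_M$ denotes constants depending only on $M$.

**Lemma 6.** Let $M$ be a sufficiently large perfect square and let $D\ge M^7$ be an integer. Let $\Gamma$ be a $D/3$-edge-connected graph on $V$ with maximum degree at most $2MD$. Let $\emptyset\ne J\subseteq V$, and suppose
$$d(A)\ge MD\quad\text{for all }A\subseteq V\setminus J\text{ with }|A|\ge M^6.$$
Then there exist

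- disjoint *groups* $g\subseteq V\setminus J$ of size at most $C_M$, each containing a *core* $g^\circ$ of size at least $M^7$;
- a partition of the groups into linearly ordered *rows*;
- a set $J'\supseteq J$ with $|J'|\le C_MD|J|$,

with the following properties.

(a) Every vertex outside $J'$ is in a group. The ends of each edge of $\Gamma-J'$ lie in groups of the same row. The cores of one row lie in one component of $\Gamma-J$.

(b) Each $S\subseteq V$ splits at most $C_Md_\Gamma(S)/D$ groups.

(c) The set $S'=\{g:|g^\circ\cap S|>|g^\circ|/2\}$ has, over all rows, at most $CM^{-1/2}d_{\Gamma-J}(S)/D$ alternations. Here $C$ is independent of $M$.

*Proof.* **Step 1: clusters.** Call $U\subseteq V\setminus J$ *expanding* if
$$e(A,U\setminus A)\ge DM^{-6.1}|A|^{0.95}\quad\text{whenever }A\subseteq U,\ |A|\le|U|/2.\tag{1}$$
A *cluster* is an expanding set of size at least $M^7$. Fix a maximal disjoint family of clusters, and let $R$ be the rest of $V\setminus J$. We claim that
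$$d(A)\ge D|A|/(6M^6)\qquad(A\subseteq R).\tag{2}$$

Split $A$ repeatedly along cuts violating (1), charging each cut equally to the vertices on its smaller side. The sides on which a given vertex is charged at least halve each time. Its total charge is therefore at most $DM^{-6.1}\sum_{i\ge0}2^{-i/20}\le30DM^{-6.1}$.

By maximality, each final part $U$ has fewer than $M^7$ vertices, so the hypotheses give $d(U)\ge D|U|/(3M^6)$. Thus $d(A)\ge D|A|(M^{-6}/3-60M^{-6.1})$, which proves (2).

**Step 2: groups inside a cluster.** Let $\mu(Q)=\min(|Q\cap S|,|Q\setminus S|)/|Q|$, and let $d_U$ be the cut function of $\Gamma[U]$. We partition each cluster $U$ into groups with cores, so that every $S$ splits at most $C_Md_U(S)/D$ groups and
$$\sum_{g\subseteq U}\mu(g^\circ)\le M^{-1/2}d_U(S)/D.\tag{3}$$

Let $s\ge M^4$ be a large integer depending only on $M$. If $|U|\le s^5$, make $U$ a single group and its own core. By (1), $d_U(S)\ge DM^{0.55}\mu(U)$, and $d_U(S)\ge DM^{-6.1}$ if $S$ splits $U$. Both requirements follow.

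Otherwise order $U$ by Lemma 4, applied in $\Gamma[U]$, and put
$$\mathcal E(f)=\frac1D\sum_{uv\in E(\Gamma[U])}(f(u)-f(v))^2+\sum_{u,v\text{ consecutive}}(f(u)-f(v))^2.$$
Then $\mathcal E(1_S)\le C_Md_U(S)/D$.

Let $h\ge0$ be supported on at most half of $U$. Apply (1) to the level sets of $h^4$, and then use Cauchy–Schwarz and the degree bound:
$$\|h\|_6^4\le\int_0^\infty|\{h^4>t\}|^{2/3}dt\le\frac{C_M}D\sum_{uv}|h(u)^4-h(v)^4|\le C_M\,\mathcal E(h)^{1/2}\|h\|_6^3.$$
Taking $h=(f-m)^\pm$ for a median $m$ of $f$ gives
$$\|f-m\|_6^2\le C_M\mathcal E(f).\tag{4}$$

Cut the order into *segments* of $s$ vertices, *candidates* of $s$ consecutive segments, and groups of $s^3$ consecutive candidates. Add the leftover vertices to the last group. At most $\mathcal E(1_S)$ groups are split. It remains to choose one candidate in each group as its core.

Write $f_I$ for the mean of $f$ on $I$. For a candidate $Q$, let
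$$q_Q(f)=s^{-1}\sum_{\text{segments }I\subseteq Q}(f_I-f_Q)^2.$$
Use $\mathcal E$ as the inner product on functions modulo constants. By (4) and Hölder's inequality, $(f_I-f_Q)^2\le C_Ms^{-1/3}\mathcal E(f)$, so $\operatorname{tr}q_Q\le C_Ms^{-1/3}$. Cauchy–Schwarz along the order gives $\sum_Qq_Q\preceq s^2\mathcal E$.

Choose a uniformly random candidate in each group. The expected sum of the chosen forms is at most $\mathcal E/s$. By (B), some choice has $\sum_gq_{g^\circ}\preceq C_Ms^{-1/3}\mathcal E$.

The quantity $\mu(Q)$ is at most twice the variance of $1_S$ on $Q$. That variance is at most $q_Q(1_S)+s^{-1}\#\{\text{split segments in }Q\}$. Hence $\sum_g\mu(g^\circ)\le C_Ms^{-1/3}d_U(S)/D$, with $C_M$ independent of $s$. For large $s$ this gives (3).

**Step 3: attaching $R$.** Put $k_1=\lfloor D/(6M^6)\rfloor$. By (2) and max-flow min-cut, there are edge-disjoint paths to $V\setminus R$, with $k_1$ of them starting at each vertex of $R$. Replace each path by an edge. Order $V\setminus R$ by Lemma 4, and add $k_1$ edges between consecutive vertices.

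This auxiliary graph is $k_1$-edge-connected, and $R$ is independent in it. By (A), it has a spanning tree with at most $C_Md_\Gamma(S)/D$ edges in each cut. In particular the tree has degrees at most $C_M$.

Attach each $u\in R$ to one of its tree neighbours. If that neighbour is in a group, add $u$ to the group. The groups still have bounded size, and (b) holds. At most $C_M|J|$ vertices are attached to $J$.

**Step 4: rows.** Put $\kappa=\sqrt M D$. Form $H$ from $\Gamma-J$ by adding, for each group $g$, a *centre* $z_g$ joined to each vertex of $g^\circ$ with weight $\kappa/|g^\circ|$. Extend $S$ by the centres of the groups in $S'$. By (3), the extended cut has weight at most $2d_{\Gamma-J}(S)$ in $H$.

For $X\subseteq V(H)$, let $b(X)$ be $d_H(X)$ plus the number of edges of $\Gamma$ from $X$ to $J$. If $X$ contains a centre, then $b(X)\ge\kappa/2$: either $X$ misses half of its core, or $X$ contains at least $M^6$ vertices of $\Gamma$.

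Start with the components of $H$ that contain centres. Repeatedly split a part along an internal cut of weight less than $\kappa/8$ that separates two centres. If $p$ parts result, then
$$p\kappa/2\le\sum_Xb(X)\le p\kappa/4+2MD|J|,$$
so $\sum_Xb(X)\le4MD|J|$. The centres in a part $X$ form a row, ordered by Lemma 4 in $H[X]$. This proves (c). Since each core lies in a connected cluster, it also proves the last assertion of (a).

Let $J'$ consist of $J$, the vertices attached to $J$, the ends of edges of $\Gamma$ leaving a part, and every group not contained in the part $X$ of its centre. Such a group is either split by $X$ or has its core outside $X$. By (b) there are at most $C_Mb(X)/D$ such groups for each $X$. Thus $|J'|\le C_MD|J|$, and (a) follows. ∎

## 4. One round of the decomposition

The constant $M$ is fixed in Lemma 12. From now on $O(\cdot)$ may depend on $M$.

An *instance* consists of an integer $D\ge M^7$, a disjoint union $T$ of paths, and a loopless graph $F$ on $V(T)$. We require that $F$ has maximum degree at most $D$ and that each of its edges has both ends on one path.

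Let $G$ consist of $F$ and $D$ copies of each edge of $T$. Its components are $D$-edge-connected. In this section $d=d_G$, and
$$\|S\|=d(S)/D,\qquad K=MD,\qquad\lambda=D/100.$$
"Few" means at most $D^{O(1)}$.

### 4.1 Blobs

For $A\subseteq U$, let $\operatorname{out}(A)$ count the edges from $A$ to the outside of $U$. A *blob* is a nonempty subset $U$ of a component of $G$ such that $d(U)\le2K$ and
$$e(A,U\setminus A)\ge\tfrac12\min\big(\operatorname{out}(A),\operatorname{out}(U\setminus A)\big)\qquad(A\subseteq U).\tag{5}$$
This is a standard well-linkedness condition; compare [6]. Let $Y(U)$ be the set of vertices of $U$ with a neighbour outside $U$.

*Every blob induces a $D/3$-edge-connected graph.* Indeed, on the side $A$ with smaller $\operatorname{out}$, we have $D\le d(A)\le3e(A,U\setminus A)$.

*If $U$ is a proper subset of a component and $d(U)\le bD\le2K$, then $U$ can be partitioned into at most $b^3$ blobs, each with boundary at most $bD$.* To see this, split repeatedly along violations of (5). The two parts have boundaries at most $\frac32\alpha\,d(U)$ and $(1-\frac\alpha2)d(U)$ for some $\alpha\le\frac12$. So the sum of the cubes of the boundaries does not increase, while every boundary is at least $D$.

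For blobs $U\subseteq B$, say that $S$ **passes through $U$ in $B$** if $S$ splits $Y(B)$ and cuts at most $\lambda$ edges of $G[B]$ that are not in $G[U]$. Such an $S$ splits no blob contained in $B\setminus U$. We also have:

> (P) If $U\subseteq B'\subseteq B\setminus Y(B)$ are blobs and $S$ passes through $U$ in $B$, then $S$ passes through $B'$ in $B$, and through $U$ in $B'$.

Indeed, if $S$ did not split $Y(B')$, moving all of $B'$ to the side containing $Y(B')$ would give a nontrivial cut of $G[B]$ with at most $\lambda$ edges.

**Lemma 7.** Every blob $B$ has a nonempty set $Z(B)$ of few vertices, with $Y(B)\subseteq Z(B)\subseteq B$, such that for each blob $U\subseteq B\setminus Z(B)$, all sets passing through $U$ in $B$ induce the same bipartition of $Y(B)$.

*Proof.* Fix three vertices of $Y(B)$. Call a blob $U\subseteq B\setminus Y(B)$ a *junction* if some partition of $B$ into three parts separates the three vertices and has at most $2\lambda$ crossing edges outside $G[U]$.

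Any two junctions $U,U'$ intersect. Otherwise $U'$ lies in one part of the partition for $U$, and conversely. One of the three vertices then lies in a part $A$ of the first partition that avoids $U'$, and in a part $A'$ of the second that avoids $U$. The nonempty set $A\cap A'$ avoids $U\cup U'$, so it has at most $4\lambda<D/3$ boundary edges in $G[B]$. This is a contradiction.

If junctions exist, let $U_0$ be an inclusion-minimal one. Every junction is connected, meets $U_0$, and is not a proper subset of it. So every junction meets $Y(U_0)$. Let $Z(B)$ consist of $Y(B)$, these sets $Y(U_0)$ for all triples, and one arbitrary vertex of $B$.

If two sets passing through $U$ gave different bipartitions of $Y(B)$, their common refinement would separate three vertices of $Y(B)$. Then $U$ would be a junction and would meet $Z(B)$. ∎

**Lemma 8.** Let $a,b\in Y(B)$ and let $\mathcal C$ be a family of disjoint blobs in $B\setminus Y(B)$. For each $c\in\mathcal C$, let $S_c\subseteq B$ pass through $c$ in $B$, with $a\in S_c$ and $b\notin S_c$. Then $\mathcal C$ has a linear order in which $c<c'$ implies $S_c\cup c\subseteq S_{c'}\setminus c'$.

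*Proof.* Take the side of $S_c$ avoiding $c'$ and the side of $S_{c'}$ avoiding $c$. Their intersection has at most $2\lambda$ boundary edges in $G[B]$, so it is empty. Hence one of these sides contains $a$ and the other contains $b$. After exchanging names if necessary, they are $S_c$ and $B\setminus S_{c'}$. This gives the inclusion, and the relation it defines is transitive. ∎

### 4.2 The hierarchy

We define a rooted forest of blobs. The roots are the components of $G$, and singleton blobs have no children.

For any other blob $B$ in the forest, apply (C) to the line graph of $G[B]$. The bags $X_t$ are sets of edges. Assign each $v\in B$ to a node $\pi(v)$ whose bag contains all edges of $G[B]$ at $v$. An edge $uv$ then lies in every bag between $\pi(u)$ and $\pi(v)$.

Mark the nodes of $\pi(Z(B))$ and the branch nodes of the subtree they span. Few nodes are marked. After deleting them, each component of the decomposition tree has one or two marked neighbours, and few components have two.

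The preimage under $\pi$ of such a component is a *region*. It avoids $Y(B)$, so its boundary is less than $K$ or $2K$, respectively. Partition each nonempty region into blobs as in §4.1. These are the **children** of $B$. Those from regions with one marked neighbour are *leaf children*.

From now on, "blob" means a member of this forest. Let $E(B)$ be the set of edges of $G[B]$ not inside a child, and let $V(B)$ be the set of their ends. The sets $E(B)$ partition $E(G)$. The children of a blob $U$ avoid $Y(U)$, so $V(B)$ is disjoint from every grandchild of $B$.

Let $\Gamma_B$ be $G[B]$ with each child contracted. Call its vertices *cells*. It is $D/3$-edge-connected and has maximum degree at most $2K$. For a marked node $t$, let $W_t$ consist of the cells in $\pi^{-1}(t)$ and the leaf children from regions adjacent to $t$.

Few cells lie outside $\bigcup W_t$. Also, few edges of $\Gamma_B$ fail to lie inside a single $W_t$. Such an edge either meets one of those few cells, or belongs to the intersection of a marked bag with the next bag toward another marked node.

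Call a child $c$ of $B$ *slim* if some set passes through $c$ in $B$. Put $L=12M^4$.

**Lemma 9.**

(a) If a cut of $\Gamma_B$ has fewer than $K$ edges, then for each $t$ one of its sides contains at most $L$ cells of $W_t$.

(b) $B$ has few slim children.

*Proof.* (a) View the cut as a cut of $G[B]$. By (C), one side $A$ contains fewer than $K$ edges of $X_t$. So fewer than $2K$ edges with an end in $A$ belong to $X_t$ or to the cut.

Each vertex of $A\cap\pi^{-1}(t)$ meets at least $D/3$ of these edges. So does each nonempty intersection of $A$ with a region whose only marked neighbour is $t$. There are thus at most $12M$ such pieces, each with at most $M^3$ cells.

(b) Fix $a,b\in Y(B)$ and $t$. Consider the slim children in $W_t$ that have a witness separating $a$ from $b$, and order them by Lemma 8. Take the witness for the middle one, $c$, and move all of $c$ to the cheaper side. The result is a cut of $\Gamma_B$ with at most $\lambda+K/2<K$ edges. By (a), there are at most $2L+2$ such children. Sum over $a,b,t$, and add the few children outside $\bigcup W_t$. ∎

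### 4.3 Traces

Suppose $B$ has parent $P$. Let $\mathcal C(B)$ be the set of grandchildren $c$ of $B$ through which some set passes in $P$. For roots put $\mathcal C(B)=\emptyset$.

If $c\in\mathcal C(B)$ has parent $B'$, then (P) shows that $B$, $B'$ and $c$ are all slim. Thus $\mathcal C(B)$ has few members.

By (P) and Lemma 7, two sets passing through $c$ in $P$ agree on $Y(B')$, after complementing one if necessary. The subset of $P\setminus B'$ on which they disagree has at most $2\lambda$ boundary edges in $G[P]$, so it is empty. They therefore cut the same subset $A_c$ of $E(B)$, which we call the **trace** of $c$.

We have $|A_c|\le\lambda<D$, so $A_c$ consists of edges of $F$. An edge in some trace is **critical**. Each blob has few critical edges.

All the sets under discussion pass through $B$ in $P$. By Lemma 7 they separate a common pair $a,b\in Y(P)$. Lemma 8 therefore orders $\mathcal C(B)$ as $c_1,\dots,c_m$, with witnesses $S_1\subset\dots\subset S_m$.

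The *position* of $v\in V(B)$ is the number of $i$ with $v\notin S_i$. An edge of $E(B)$ whose ends have positions $p\le p'$ belongs to $A_{c_i}$ exactly when $p<i\le p'$.

### 4.4 The next instance

For each nonsingleton blob $B$, let $J_B$ consist of the following few cells:

- $L+1$ cells of each $W_t$, or all of $W_t$ if it is smaller;
- the cells outside $\bigcup W_t$, and the ends of edges not inside a single $W_t$;
- the slim children;
- the cells containing a vertex of $Y(B)$ or an end of a critical edge of $B$.

Each component of $\Gamma_B-J_B$ lies in one $W_t$. Suppose a set of cells avoids $J_B$ and has boundary less than $K$. It meets at most $3M$ of the $W_t$, and by Lemma 9(a) it has at most $L$ cells in each. So it has fewer than $M^6$ cells.

Lemma 6 therefore applies to $(\Gamma_B,J_B)$. It gives groups, rows, and a set $J_B'$ of few cells. An edge of $F$ in $E(B)$ **finishes** if it has an end in a cell of $J_B'$, and **continues** otherwise. Few edges of each $E(B)$ finish, and all critical edges do.

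The next instance has the groups as vertices and the rows as paths. Each continuing edge joins the groups of its ends, and is discarded if it becomes a loop. Its parameter is $D'=\Lambda D$, where $\Lambda=\Lambda(M)$ is large enough for the degree bound and for Lemma 12.

Each blob has a vertex that is in none of its children, so there are at most $2|V(G)|$ cells in all. The next instance thus has at most $2|V(G)|/M^7$ vertices.

**Lemma 10.** The edges at a vertex $v$ belong to at most two sets $E(B)$, and its continuing edges belong to at most one. If $v$ is an end of a critical edge, then all edges of $F$ at $v$ finish.

*Proof.* Let $B$ be the smallest blob containing $v$. If $v\notin Y(B)$, all its edges are in $E(B)$, and the assertions follow from the definition of $J_B$.

Otherwise let $P$ be the parent of $B$. Since $v\notin Y(P)$, its edges are in $E(B)\cup E(P)$, and those of $F$ in $E(B)$ finish. If $v$ meets a critical edge of $P$, then $B\in J_P$. If it meets a critical edge of $B$, then $B$ is slim, so again $B\in J_P$. ∎

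### 4.5 How a cut meets the hierarchy

Everything so far is independent of the cut. Now fix $S\subseteq V(G)$.

The blobs split by $S$ form a subforest. Its leaves are disjoint and each contains at least $D/3$ cut edges, so it has at most $3\|S\|$ leaves. In particular, any $n$ split blobs have at most $n+3\|S\|$ split children.

Call a split blob $B$ *plain* if it has exactly one split child and at most $\lambda/3$ edges of $E(B)$ are cut. Only $O(\|S\|)$ split blobs are not plain. Hence the plain blobs form $O(\|S\|)$ maximal descending paths.

Let $B_1,\dots,B_r$ be such a path, and let $B_{r+1}$ be the split child of $B_r$. Suppose $S$ does not split $Y(B_{i+1})$. Moving $B_{i+1}$ to the side of $Y(B_{i+1})$ leaves at most $\lambda/3$ cut edges in $G[B_i]$, so the resulting cut is trivial. Thus $S$ cuts no edge of $E(B_i)$ and does not split $Y(B_i)$.

It follows that there is $q\in\{1,\dots,r+2\}$ such that $S$ splits $Y(B_i)$ exactly when $i\ge q$. Classify the blobs as follows.

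- **Idle:** the unsplit blobs, and the $B_i$ with $i\le q-2$. No edge of $E(B)$ is cut.
- **Transit:** the $B_i$ with $q<i<r$. Here $S$ passes through $B_{i+2}$ in $B_{i-1}$, so the cut edges of $E(B_i)$ are exactly $A_{B_{i+2}}$.
- **Busy:** all the others. There are $O(\|S\|)$ of them.

Define
$$\gamma(B)=1+\#\{\text{split grandchildren of }B\}+\tfrac1D\#\{\text{cut edges of }G[B]\text{ not inside a grandchild}\}.$$
Transit blobs need no estimate on $\gamma$. The sum of $\gamma$ over all busy blobs and their split children is $O(\|S\|)$.

**Lemma 11.**

(a) In the order along $T$, the set $S$ has $O(\gamma(B))$ alternations on $V(B)$.

(b) The critical edges of $B$ cut by $S$ are covered by $O(\gamma(B))$ traces.

*Proof.* (a) The subpaths of $T$ between consecutive vertices of $V(B)$ are edge-disjoint. Consider one whose ends are separated by $S$. It either leaves $B$, or enters a split grandchild, or contains a cut edge of $G[B]$ that is not inside a grandchild. At most $2M$ edges of $T$ leave any blob, and each edge of $T$ has $D$ copies. The bound follows.

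(b) Use the notation of §4.3, with $S_0=c_0=c_{m+1}=\emptyset$ and $S_{m+1}=P$. For $0\le i\le m$ define the *slab*
$$Q_i=\big(B\cap(S_{i+1}\cup c_{i+1})\big)\setminus(S_i\setminus c_i).$$
It contains the vertices of position $i$. We have $Q_{i-1}\cap Q_i=c_i$, and nonconsecutive slabs are disjoint. A grandchild that meets a slab is contained in it.

Suppose $S$ splits $Q_i$ but no grandchild in it. Put $B\cap S_i$ on the side of $c_i$, and $B\setminus S_{i+1}$ on the side of $c_{i+1}$. The resulting nontrivial cut of $G[B]$ has at most $2\lambda$ edges not inside $Q_i$. So $S$ cuts at least $D/3-2\lambda$ edges inside $Q_i$, none of them inside a grandchild. Hence $S$ splits $O(\gamma(B))$ slabs.

If an edge with positions $p<p'$ is cut, then some $Q_i$ with $p\le i\le p'$ is split. The edge lies in $A_{c_i}$ or $A_{c_{i+1}}$. ∎

### 4.6 Passing the cut to the next instance

For a busy blob $B$, round $S$ to a cut $\bar S$ of $\Gamma_B$: put each child on the side that contains the majority of the inner ends of its boundary edges. Put a group of $B$ into $S'$ if the majority of its core is in $\bar S$. Groups of idle and transit blobs are not put into $S'$.

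Let $h$ be a half-edge of a continuing edge of $E(B)$, at a vertex $v$ whose cell is in the group $g$. Define
$$\operatorname{dev}(h)=\begin{cases}1_S(v)-1_{S'}(g)&\text{if $B$ is busy},\\0&\text{otherwise.}\end{cases}$$
Continuing edges of idle and transit blobs are not cut. So for every continuing edge, with half-edges $h,h'$,
$$1_S(v)-1_S(v')=\operatorname{dev}(h)-\operatorname{dev}(h')+1_{S'}(g)-1_{S'}(g').\tag{6}$$

A **bundle** is the set of continuing half-edges at one cell of some $\Gamma_B$, ordered along $T$. It has at most $2K$ elements.

**Lemma 12.** For suitable absolute constants $M$ and $\Lambda$:

(a) $\operatorname{dev}$ is a sum, with coefficients $\pm1$, of indicators of $O(\|S\|)$ disjoint intervals of bundles.

(b) $\|S'\|\le\frac12\|S\|$, where $\|S'\|$ is computed in the next instance.

*Proof.* (a) A bundle at a split child $c$ of a busy blob needs $O(\gamma(c))$ intervals, by Lemma 11(a) and $Y(c)\subseteq V(c)$. On any other bundle $\operatorname{dev}$ is constant, and it is nonzero only if $\bar S$ splits the group. Now
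$$\sum_{B\text{ busy}}d_{\Gamma_B}(\bar S)\le d(S)+K\cdot O(\|S\|)=O(D\|S\|).$$
By Lemma 6(b), $O(\|S\|)$ groups are split, and each has $O(1)$ cells.

(b) For a child $c$, let $\theta(c)$ be the number of its boundary edges whose inner end is on the minority side. Then $\theta(c)\le K$, and $\theta(c)\le K/2$ for leaf children. For busy $B$ put
$$\beta=|E(B)\cap\delta(S)|+\sum_c\theta(c),\qquad\theta^*=\max_c\theta(c),$$
where $c$ ranges over its children and an empty maximum is zero.

If $\beta<K$, then $d_{\Gamma_B}(\bar S)<K$. Cores have more than $2L$ cells, so by Lemma 9(a) all cores in one $W_t$ have the same majority. The rows of $B$ then have no alternations.

If $\beta\ge K$, then
$$d_{\Gamma_B-J_B}(\bar S)\le2(\beta-\theta^*).\tag{7}$$
Indeed, if a leaf child attains $\theta^*$, then $\theta^*\le\beta/2$. Any other child is in $J_B$ and contributes nothing to the left side.

For $s>0$, let $n(s)$ be the number of inclusion-minimal blobs with $\theta>s$. These are disjoint, and each contains at least $\max(s/2,D/3)$ cut edges, by (5) and edge-connectivity. If $n_B(s)$ children of $B$ have $\theta>s$, then counting leaves gives $\sum_B(n_B(s)-1)^+\le n(s)$. Hence
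$$\sum_B\Big(\sum_c\theta(c)-\theta^*\Big)\le\int_0^K\frac{d(S)\,ds}{\max(s/2,D/3)}\le C\,d(S)\log M.$$

By (7) and Lemma 6(c), $S'$ has at most $CM^{-1/2}\log M\cdot\|S\|$ alternations, with $C$ independent of $M$. Fix $M$ so that this is at most $\|S\|/4$.

By (6) and (a), $S'$ cuts at most $d_F(S)+2K\cdot O(\|S\|)=O(D\|S\|)$ continuing edges. For large $\Lambda$ this is at most $D'\|S\|/4$. ∎

## 5. Proof of Theorem 3

We may assume that $D$ is large. Put $\ell=\log D$ and $\varepsilon=\ell^2/\sqrt D\le1$.

Start from the instance in which $T$ is the path given by the vertex order, and iterate Section 4 until no vertices remain. Round $j\ge0$ has parameters $D_j=\Lambda^jD$ and $K_j=MD_j$. Put $\ell_j=\log D_j=\ell+O(j)$. Every edge of $F$ either finishes in exactly one round or is discarded as a loop.

### 5.1 Sorting the critical edges

Consider the critical edges of one blob in round $j$. The *length* of an edge is the difference between the positions of its ends. Each position has two *ports*, one for edges whose left end is there and one for edges whose right end is there. If the edges at a port are sorted by decreasing length, every trace contains an initial segment of them.

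**Lists.** Put $r_0=\lceil\log_2D\rceil$. For large $r$, let $H_r$ be the set of all critical edges. For $r$ descending to $r_0$, obtain $H_r$ from $H_{r+1}$ by visiting the ports in turn. At each port remove all but the $2^r$ longest remaining edges. The edges removed there, sorted by decreasing length, form a *list of rank $r$*.

Such a list has at most $2^r$ edges, and $H_r$ has at most $2^r$ edges at each port. A trace meeting a list of rank $r$ contains $2^r$ edges of $H_{r+1}$ at that port. Therefore
$$\text{a trace $A$ meets at most }2^{1-r}|A\cap H_{r+1}|\text{ lists of rank }r.\tag{8}$$

Call the edges of $H_{r_0}$ **light**, and write $A_c^\circ=A_c\cap H_{r_0}$.

**Leaders and pairs.** Process the light edges by decreasing length. Make an edge a *leader* if both of its ports have fewer than two leaders so far. Otherwise append it to the *queue* of one of its ports that has two leaders. In each queue, pair the first edge with the second, the third with the fourth, and so on.

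A trace that meets a queue meets it in an initial segment and contains both leaders at its port. Each leader has two ports. Hence, if paired edges get opposite signs,
$$|x(\text{non-leaders in }A_c^\circ)|\le\#\{\text{leaders in }A_c^\circ\}.\tag{9}$$

**Control edges.** Put $R_j=\lceil C_1\ell_j^2/\varepsilon\rceil$, with $C_1$ a large constant. Repeat the following $R_j$ times: choose an inclusion-minimal set of previously unchosen leaders that meets every trace containing an unchosen leader. The chosen edges are the *control edges*.

A minimal cover by intervals covers each point at most twice. So the number $n_c$ of control edges in $A_c$ satisfies
$$n_c\le2R_j,\qquad\text{and either $n_c\ge R_j$ or every leader in $A_c$ is a control edge.}\tag{10}$$

**A second order on each bundle.** Consider a bundle of round $i$. By Lemma 10, its surviving half-edges lie at a single vertex in every later round. By the same lemma, those that ever become critical do so in a single round, at a single vertex, in at most two blobs. Consequently a bundle contains at most
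$$8\text{ control half-edges},\qquad 8D\text{ light half-edges},\qquad 2^{r+3}\text{ half-edges from the sets }H_{r+1}.\tag{11}$$

Give the bundle a second order. List its light half-edges first, blob by blob, sorted by the position of the other end. Put the remaining half-edges last. Each set $A_c^\circ$ then meets the bundle in an interval of the second order.

### 5.2 Choosing the signs

Orient the critical edges from left to right, and all other edges arbitrarily. For a function $u$ on half-edges, put $u^\pm(e)=u(\text{head})\pm u(\text{tail})$.

In an ordered set of size $n$, each element lies in $O(\log 2n)$ dyadic intervals, and each interval is a disjoint union of $O(\log2n)$ of them. We use the following atoms, restricted to the non-control edges.

1. For each bundle of round $i$, and each intersection $Q$ of a dyadic interval in its first order with one in its second: the vectors $1_Q^+$ and $1_Q^-$, with weight $(i+1)^2\ell_i^2$.
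2. For each blob of round $j$, order the half-edges of its finishing edges along the path, and separately order the half-edges of its light edges by position. For each dyadic interval $I$ of either order: the vector $1_I^-$, with weight $\ell_j$.
3. For each list of rank $r$: the indicators of its dyadic intervals, with weight $r$.

Bundles and sets of finishing edges have few elements, and $\sum(i+1)^{-2}<\infty$. So Lemma 5 applies with $\rho=O(1)$. Use it, with the pairs above, to sign all non-control edges.

The indicator of $A_c^\circ$ is $1_I^-$ for a final segment $I$ of the position order, so it has price $O(\ell_j^2)$. The implied constants do not depend on $C_1$. Thus for large $C_1$, the sum $\xi_c$ of the signs of the non-control edges in $A_c^\circ$ satisfies
$$|\xi_c|\le8\varepsilon|A_c^\circ|+R_j.$$
Let $\hat\xi_c$ be the point of $[-n_c,n_c]$ closest to $\xi_c$. By (9) and (10),
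$$|\xi_c-\hat\xi_c|\le8\varepsilon|A_c^\circ|.$$

We sign the control edges from the top of each hierarchy downward, using a potential $\varphi$ that is zero at the roots. All control edges of $B$ get the sign
$$\sigma(B)=\begin{cases}-1&\text{if }\varphi(B)\ge0,\\+1&\text{otherwise.}\end{cases}$$
For $c\in\mathcal C(B)$ put $s(c)=\sigma(B)n_c+\hat\xi_c$. For all other blobs put $s(c)=0$. Set
$$\varphi(c)=\varphi(\text{parent of }c)+s(c).$$
For $c\in\mathcal C(B)$ we then have
$$|x(A_c^\circ)-s(c)|\le8\varepsilon|A_c^\circ|,\qquad0\le\sigma(B)s(c)\le4R_j.\tag{12}$$

It follows by induction that
$$|\varphi|\le8R_j\quad\text{in round }j.\tag{13}$$
Indeed, let $c$ be a grandchild of $B$. If $\varphi(B)<0$, two steps of size at most $4R_j$ give $\varphi(c)\le8R_j$. If $\varphi(B)\ge0$, then $s(c)\le0$, so $\varphi(c)$ is at most the potential of its parent. The lower bound is symmetric.

### 5.3 Estimating a cut

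Fix $S$, and put $N=\|S\|=\operatorname{alt}(S)+d_F(S)/D$. We must show that $x(\delta_F(S))=O(\varepsilon DN)$.

Define $S^{(0)}=S$ and $S^{(j+1)}=(S^{(j)})'$. By Lemma 12, $\|S^{(j)}\|\le2^{-j}N$, and round $i$ has $O(2^{-i}N)$ deviation intervals.

Let $y(e)=1_S(\text{head})-1_S(\text{tail})$, so that $x(\delta_F(S))=\sum x_ey(e)^2$. Let $\nu(h)$ be the sum of $\operatorname{dev}(h)$ over all rounds in which $h$ continues. If $e$ finishes in round $j$, let $\omega(e)$ be the difference of $1_{S^{(j)}}$ between its head and tail in that round. If $e$ is discarded, let $\omega(e)=0$. By (6),
$$y=\nu^-+\omega.\tag{14}$$

Each transit blob has a cut trace $A_c$. Let $\mathcal A$ be the union of the sets $A_c^\circ$ over the transit blobs of all rounds. By (14), an edge of a cut trace is either cut by $S$ or has a half-edge in a deviation interval. So (11) gives
$$|\mathcal A|=O(DN).\tag{15}$$

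Let $e\in\mathcal A$ finish in round $j$. It belonged to a busy blob in every earlier round, since otherwise its paths in all later rounds would be disjoint from the cut sets. Hence, at each end of $e$, $\nu$ is the original value of $1_S$ minus the value of $1_{S^{(j)}}$.

The latter values differ at the two ends. So $\nu\in\{0,1\}$ at one end and $\nu\in\{0,-1\}$ at the other, and $e$ is uncut by $S$ precisely when exactly one of them is nonzero. That is, $y(e)^2=1-\nu^+(e)^2$.

With $y_1=y\,1_{\mathcal A^c}$ and $y_2=\nu^+1_{\mathcal A}$, we obtain
$$x(\delta_F(S))=x(\mathcal A)+\sum_{e\text{ control}}x_e\big(y_1(e)^2-y_2(e)^2\big)+\sum_{e\text{ non-control}}x_e\big(y_1(e)^2-y_2(e)^2\big).\tag{16}$$

**The first term.** In round $j$ the transit blobs form $O(2^{-j}N)$ descending paths. Along each path the numbers $s(c)$ of the cut traces telescope to a difference of two potentials. By (12), (13) and (15),
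$$|x(\mathcal A)|\le8\varepsilon|\mathcal A|+\sum_jO(2^{-j}NR_j)=O(\varepsilon DN+\ell^2N/\varepsilon).$$

**The second term.** A contributing control edge either has a half-edge in a deviation interval, or is cut by $S^{(j)}$ in a busy blob of its round $j$. By (11), there are $O(N)$ edges of the first kind. By Lemma 11(b) and (10), a busy blob $B$ has $O(R_j\gamma(B))$ of the second kind. The total is $O(\ell^2N/\varepsilon)$.

**The third term.** We have $\|y_1\|_2^2\le DN$ and $\|y_2\|_2^2\le|\mathcal A|=O(DN)$. We show that both vectors have price $O(\ell^4N)$.

The set $\mathcal A$ meets each bundle in at most two intervals of its second order. So the part of a round-$i$ deviation interval inside $\mathcal A$, or outside it, is a disjoint union of $O(\ell_i^2)$ sets $Q$ of type 1. Hence $y_2$ and $\nu^-1_{\mathcal A^c}$ have price at most
$$\sum_iO\big(2^{-i}N(i+1)^2\ell_i^4\big)=O(\ell^4N).$$

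By (14), it remains to price $\omega\,1_{\mathcal A^c}$. It vanishes on idle blobs. On a busy blob $B$ of round $j$, Lemma 11(a) and the atoms of type 2 give price $O(\gamma(B)\ell_j^2)$. These prices sum to $O(\ell^2N)$.

On a transit blob, $\omega\,1_{\mathcal A^c}$ is plus or minus the indicator of $A_c\setminus A_c^\circ$, which is a union of initial segments of lists. By (8) and the atoms of type 3, its price is
$$O\Big(\sum_{r\ge r_0}r^22^{-r}|A_c\cap H_{r+1}|\Big).$$
Sum this over all transit blobs. The edges cut by $S$ contribute $O(r_0^22^{-r_0}DN)=O(\ell^2N)$. Every other edge counted has a half-edge in a deviation interval. By (11), one interval of round $i$ accounts for at most
$$O\Big(\sum_rr^22^{-r}\min(2K_i,2^{r+3})\Big)=O(\ell_i^3).$$
All intervals together therefore contribute $O(\ell^3N)$.

Lemma 5 now bounds the third term of (16) by $O(\varepsilon DN+\ell^4N/\varepsilon)$. Since $\ell^4/\varepsilon=\varepsilon D$, all three terms are $O(\varepsilon DN)$. This proves Theorem 3. ∎

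## 6. Consequences

**Proof of Theorem 1.** Order $V(G)$ by Lemma 4, so that $\operatorname{alt}(S)\le Cd(S)/k$. Replace each vertex by consecutive copies, one for each half-edge of $F$ at it. Then $F$ becomes a matching. Apply Theorem 3 with $D=k$ to the sets consisting of all copies of the vertices of $S$. ∎

**Sharpness.** Take any signing of $K_{k+1}$, and divide its vertices into nearly equal halves $U,U'$. For a uniformly random $A\subseteq U$ and each $v\in U'$, the signed sum of the edges from $v$ to $A$ has expected absolute value $\Omega(\sqrt k)$. So there are $A\subseteq U$ and $B\subseteq U'$ such that the signed sum between $A$ and $B$ has absolute value $\Omega(k^{3/2})$. That sum equals
$$\tfrac12\big(x(\delta(A))+x(\delta(B))-x(\delta(A\cup B))\big).$$
All cuts have $O(k^2)$ edges, so one of these three has relative imbalance $\Omega(1/\sqrt k)$.

**Proof of Corollary 2.** We use the estimate $\sum_{i\ge0}\varepsilon_{2^ik}=O(\varepsilon_k)$.

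(a) We round one binary digit at a time, as in [12]. For bounded $k$, rounding down suffices, so assume that $k$ is large. By approximation we may assume that $p$ is dyadic.

If $p\in2^{-i}\mathbb Z^E$ with $i\ge1$, form the graph with $2^ip_e$ copies of each edge $e$. Apply Theorem 1 with $F$ containing one copy of each edge of odd multiplicity, and replace $p$ by $p+2^{-i}x$. While all cuts have weight at least $k/2$, this changes each cut by a factor $1\pm O(\varepsilon_{2^{i-1}k})$. The errors sum to $O(\varepsilon_k)$, so that condition persists. No coordinate crosses an integer.

(b) Let $G$ be $k$-edge-connected with $k\ge s+t+2C\varepsilon_kk$. Apply (a) to the constant vector $p=s/k+C\varepsilon_k$. Since $p\,\varepsilon_{pk}\le\varepsilon_k$, we get an edge set containing a fraction $p\pm C\varepsilon_k$ of every cut. This set is $s$-edge-connected, and its complement is $t$-edge-connected.

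(c) Let $k=\lceil C\epsilon^{-2}\log^4(1/\epsilon)\rceil$ with $C$ large. Take $\lceil2^nk\eta_e\rceil$ copies of each edge, with $n$ so large that this is at most $(1+\epsilon/10)2^nk\eta_e$. This graph is $2^nk$-edge-connected. Halving it $n$ times by Theorem 1 partitions it into $2^n$ subgraphs, each with $(1\pm\epsilon/4)k\,\eta(\delta(S))$ edges in every cut.

The number of edges crossing a vertex partition is half the sum of the boundaries of its classes. So in each subgraph, at least $(1-\epsilon/4)k(q-1)$ edges cross every partition into $q$ classes. By the Nash-Williams–Tutte tree packing theorem, each subgraph contains at least $(1-\epsilon/2)k$ edge-disjoint spanning trees.

Choose uniformly among all these trees. Each has at most $2k\,\eta(\delta(S))$ edges in $\delta(S)$. An edge $e$ is used with probability at most $\frac{1+\epsilon/10}{1-\epsilon/2}\eta_e\le(1+\epsilon)\eta_e$. ∎

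## References

1. N. Albin, J. Clemens, D. Hoare, P. Poggi-Corradini, B. Sit, S. Tymochko, *Fairest edge usage and minimum expected overlap for random spanning trees*, arXiv:1805.10112.
2. N. Anari, S. Oveis Gharan, *Effective-resistance-reducing flows, spectrally thin trees, and asymmetric TSP*, FOCS 2015.
3. J. Bang-Jensen, A. Yeo, *Decomposing k-arc-strong tournaments into strong spanning subdigraphs*, Combinatorica 24 (2004).
4. P. Brändén, *Hyperbolic polynomials and the Kadison–Singer problem*, arXiv:1809.03255.
5. J. Carmesin, R. Diestel, M. Hamann, F. Hundertmark, *k-blocks: a connectivity invariant for graphs*, SIAM J. Discrete Math. 28 (2014). See also the statement in T. Korhonen, arXiv:2411.02658, §1.
6. J. Chuzhoy, *On vertex sparsifiers with Steiner nodes*, STOC 2012.
7. N. Harvey, N. Olver, *Pipage rounding, pessimistic estimators and matrix concentration*, SODA 2014.
8. D. Karger, *Random sampling in cut, flow, and network design problems*, Math. Oper. Res. 24 (1999).
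9. N. Klein, N. Olver, Z. S. Yeoh, *Removing spanning trees better than Nash-Williams*, arXiv:2612.02321.
10. J. Komlós, E. Szemerédi, *Topological cliques in graphs II*, Combin. Probab. Comput. 5 (1996).
11. L. Lovász, *On some connectivity properties of Eulerian graphs*, Acta Math. Acad. Sci. Hungar. 28 (1976).
12. L. Lovász, J. Spencer, K. Vesztergombi, *Discrepancy of set-systems and matrices*, European J. Combin. 7 (1986).
13. A. Marcus, D. Spielman, N. Srivastava, *Interlacing families II: mixed characteristic polynomials and the Kadison–Singer problem*, Ann. of Math. 182 (2015).
14. OpenAI, *The strong thin tree conjecture*, preprint, September 2026, github.com/openai/math.
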